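\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\lb}{\underline{\ell}}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\begin{document}

\title[Angular momentum and area without symmetry]{Quasi-local angular momentum of black holes: the area inequality without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the inequality $8\pi|J|\le A$ between the angular momentum and the area of a dynamical black hole without assuming any symmetry. The black hole is represented by a stable marginally outer trapped sphere in a spacetime with the dominant energy condition. We first establish the inequality for the quasi-local angular momentum of Chen, Wang and Yau. Their definition reaches the horizon through an isometric embedding into $\R^3$, which rapidly rotating horizons do not admit. For an arbitrary horizon we prove the inequality for the angular momentum about any pair of poles, and show that equality characterizes the extreme Kerr horizon. This result holds in sharp form with a cosmological constant of either sign, and extends to charged black holes. For a general area-preserving rotation the inequality fails, even in the Kerr spacetime, and we find a correction term that restores it. Finally we assign to every stable horizon a spin that involves no choice of axis, equals the Komar value in axial symmetry, and obeys the same sharp bound.
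\end{abstract}
\maketitle

\section{Introduction}

A Kerr black hole cannot rotate arbitrarily fast. Its horizon area $A$ and angular momentum $J$ satisfy
\begin{equation}\label{AJ}
8\pi|J|\le A,
\end{equation}
with equality in the extreme case. Both sides of \eqref{AJ} refer only to the horizon, so one may ask whether it holds for a black hole far from equilibrium, for instance during a merger. Even to state the question one needs a quasi-local angular momentum, and finding one is the second problem on Penrose's list \cite{Penrose}. Chen, Wang and Yau \cite{CWY} proposed a solution. They embed the surface isometrically in Minkowski spacetime, using the optimal embedding of \cite{WY}, and transplant the rotation Killing fields to it. They justified the definition by its behavior in axial symmetry and at spatial infinity. Inequality \eqref{AJ} is a test in the strong field region.

In axial symmetry $J$ is the Komar integral and \eqref{AJ} is a theorem. Hennig, Ansorg and Cederbaum \cite{HAC} proved it for stationary black holes. Dain and Reiris \cite{DR} proved it for stable minimal surfaces in maximal slices, building on \cite{ADG}, and Jaramillo, Reiris and Dain \cite{JRD} proved it for stable marginally trapped surfaces. Charges and a positive cosmological constant were included in \cite{GJR,GRS,BK}. These proofs use the symmetry to reduce the problem to a variational problem for maps into a hyperbolic space. The surveys \cite{DG,AK2} state the inequality only in axial symmetry, and the recent work on the Kerr--Newman Penrose inequality \cite{OA1} also assumes it.

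Much less is known without symmetry. Stability bounds the electric charge \cite{DJR} and the $L^2$ norm of the connection form of the normal bundle; see \cite{BF,GS}. Several substitutes for the axial Killing field have been proposed \cite{AK,Hayward,CW,Korz}, and \eqref{AJ} has been tested numerically on merging black holes \cite{Lovelace}. We know of no earlier proof of \eqref{AJ} for any definition of $J$ on horizons without symmetry. In this article we give such proofs.

Throughout, a \emph{stable horizon} is a stable marginally outer trapped 2-sphere in a spacetime with cosmological constant $\Lambda$ whose matter satisfies the dominant energy condition (Definition \ref{stable}). If its Gauss curvature is positive, the optimal embeddings of nearby surfaces constructed by Chen \cite{Chen} converge to the Weyl embedding of the horizon into $\R^3$. The Chen--Wang--Yau angular momentum then has a limit, which is a vector in $\R^3$ (Proposition \ref{limit}).

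\vskip 10pt
\noindent{\bf Theorem A} (Theorem \ref{thmA})
{\it Let $\Sigma$ be a stable horizon with positive Gauss curvature, and let $\Lambda\ge0$. Its Chen--Wang--Yau angular momentum $J$ satisfies $8\pi|J|<A$. More precisely, for each unit vector $n$,
\[(8\pi\, J\cdot n)^2\le 4A_n(A-A_n)\Big(1-\frac{\Lambda A}{4\pi}\Big),\]
where $A_n$ is the area of the projection of the embedded surface onto $n^\perp$.}
\vskip 10pt

The Kerr horizon has negative curvature at its poles when $|a|>\sqrt3\,m/2$, and optimal embeddings need not exist near a horizon that does not embed in $\R^3$ \cite{ZAY}. To reach the extreme case we therefore use rotations defined on the horizon itself. An \emph{axis} is a pair of disjoint geodesic balls, each of area at most $A/2$. The rotation about it moves points along the geodesic circles around the two centers. In axial symmetry, the two caps of area $A/2$ about the poles form an axis, and its angular momentum is the Komar integral.

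\vskip 10pt
\noindent{\bf Theorem B} (Theorems \ref{thmB} and \ref{rigid})
{\it The angular momentum $J$ of a stable horizon about any axis satisfies
\[(8\pi J)^2\le A^2\Big(1-\frac{\Lambda A}{4\pi}\Big)\Big(1-\frac{\Lambda A}{12\pi}\Big).\]
If equality holds and $J\neq0$, then the metric and the curvature of the normal bundle are those of an extreme Kerr horizon, or of an extreme Kerr--(anti-)de Sitter horizon when $\Lambda\neq 0$.}
\vskip 10pt

Thus axial symmetry is a consequence of equality and not a hypothesis. The charged version is Theorem \ref{charged}. One can also dispense with the choice of an axis.

\vskip 10pt
\noindent{\bf Theorem C} (Theorem \ref{thmC})
{\it Let $\Lambda\ge0$. Every stable horizon has a spin $S\geq 0$, determined by its metric and the curvature of its normal bundle (Definition \ref{spin}), that equals the absolute value of the Komar angular momentum when these data are axially symmetric. It satisfies $8\pi S\le A$, with equality only for the extreme Kerr horizon.}
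\vskip 10pt

Some care in choosing the rotation is unavoidable. The extreme Kerr horizon itself carries area-preserving circle actions, arbitrarily close to the axial one, for which $8\pi J>A$ (Proposition \ref{fails}). Theorem \ref{defect} gives a bound for all such actions, with a correction that vanishes for isometries.

The proofs begin with an identity (Proposition \ref{basic}) that bounds the angular momentum of a divergence-free field $*dz$ by the quadratic form $\int|\nabla z|^2+(K-\Lambda)z^2$, where $K$ is the Gauss curvature. It refines the completion of the square of Galloway and Schoen \cite{GS}. What remains is a problem about the metric alone. For Theorem A we solve it with the planar isoperimetric inequality on level sets, an idea that Topping \cite{Topping} used for Wente's estimate. For Theorem B we use Fiala's inequality for geodesic circles, which was applied to stability operators by Pogorelov \cite{Pog} and Castillon \cite{Castillon}. No harmonic maps are needed, so we also obtain short proofs of the inequalities of \cite{DR,JRD,GRS,BK} for axially symmetric spheres.

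\section{Definition of quasi-local angular momentum on a horizon}

Let $N$ be a time-oriented four-dimensional spacetime with Einstein tensor $G=8\pi T-\Lambda g$, where $T$ satisfies the dominant energy condition. Let $\Sigma$ be a smooth oriented spacelike 2-sphere in $N$, with induced metric $\sigma$, Gauss curvature $K$ and area $A$. Functions are integrated against the area element $d\Sigma$. We identify vectors and one-forms by $\sigma$ and write $*$ for rotation by a right angle, so that $**=-1$ and $d*dz=\Delta z\,d\Sigma$.

Choose an orthonormal normal frame with $e_3$ outward spacelike and $e_4$ future timelike, and set
\[\alpha(\cdot)=\langle\nabla^N_{(\cdot)}e_3,e_4\rangle,\qquad \ell=e_4+e_3,\qquad \lb=e_4-e_3 .\]
A change of frame alters $\alpha$ by an exact form, so the curvature $d\alpha$ of the normal bundle is invariant. Let $\chi$ be the second fundamental form with respect to $\ell$, and let $\theta$ be its trace.

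\begin{definition}\label{stable} (see \cite{AMS,JRD})
$\Sigma$ is a stable horizon if $\theta=0$ and there are smooth functions $\psi>0$ and $\gamma\ge0$ such that the first variation of $\theta$ along $\gamma\ell-\psi\lb$ is nonnegative.
\end{definition}

This includes every spherical outermost marginally outer trapped surface of an initial data set \cite{AMS}. Stability enters our arguments only through the following standard lemma.

\begin{lemma}\label{Y}
On a stable horizon, the one-form $Y=-\alpha-d\log\psi$ satisfies
\begin{equation}\label{mu}
\mu:=K-\Lambda+\dv Y-|Y|^2\ \ge\ 4\pi T(\ell,\lb)\ \ge\ 0 .
\end{equation}
\end{lemma}
\begin{proof}
When $\theta=0$, the variation formulas of \cite{AMS} read
\[\begin{split}
\delta_{\gamma\ell}\theta&=-\gamma\big(|\chi|^2+G(\ell,\ell)\big),\\
\tfrac12\delta_{-\psi\lb}\theta&=-\Delta\psi-2\alpha(\nabla\psi)+\big(K-\tfrac12G(\ell,\lb)-\dv\alpha-|\alpha|^2\big)\psi .
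\end{split}\]
The first line is nonpositive, so the second is nonnegative. Divide it by $\psi$ and use $\frac12G(\ell,\lb)=\Lambda+4\pi T(\ell,\lb)$.
\end{proof}

Every divergence-free vector field on $\Sigma$ has the form $\xi=*dz$, where the stream function $z$ is unique up to a constant. We allow $z$ to be Lipschitz.

\begin{definition} (see \cite{AK,Hayward})
The angular momentum of $\Sigma$ with respect to $\xi=*dz$ is
\begin{equation}\label{J}
J[z]=-\frac1{8\pi}\int_\Sigma\alpha(\xi)=\frac1{8\pi}\int_\Sigma z\,d\alpha=\frac1{8\pi}\int_\Sigma\langle Y,*dz\rangle .
\end{equation}
\end{definition}

If $\xi$ is a Killing field of period $2\pi$, this is the Komar angular momentum, up to the choice of orientation.

We now relate \eqref{J} to the definition of \cite{CWY}. Given a smooth map $w=(w^1,w^2):\Sigma\to\R^2$, let $z_w$ be defined by the Hodge decomposition
\begin{equation}\label{hodge}
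w^1dw^2-w^2dw^1=d\phi+*dz_w,\qquad\text{so that}\qquad \Delta z_w\,d\Sigma=2\,dw^1\wedge dw^2 .
\end{equation}
If $w=(X^1,X^2)$ consists of two coordinates of an isometric embedding $X$, the left side of the first equation is the tangential part $Z^\top$ of the Killing field $Z=X^1\partial_2-X^2\partial_1$.

Suppose that a surface has spacelike inward mean curvature vector $H$, and let $(X,T_0)$ be an optimal isometric embedding into $\R^{3,1}$, with $T_0=\partial_0$ and time function $\tau$. Since $\langle Z,T_0\rangle=0$, the angular momentum of \cite[Definition 2.2]{CWY} is
\begin{equation}\label{cwy}
\begin{split}
&E(\Sigma,X,T_0,Z)=-\frac1{8\pi}\int_\Sigma\langle j,Z^\top\rangle,\\
&j=\rho\,d\tau-d\sinh^{-1}\frac{\rho\Delta\tau}{|H_0||H|}-\alpha_{H_0}+\alpha_H .
\end{split}
\end{equation}
Here $H_0$ is the mean curvature vector of the image, and $\alpha_H$ and $\alpha_{H_0}$ are the connection forms of the frames determined by $H$ and $H_0$. The mass density $\rho$ satisfies $|\rho|\le|H_0|+|H|$. Optimality means that $\dv j=0$.

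\begin{proposition}\label{limit}
Suppose $K>0$, and let $X:\Sigma\to\R^3=T_0^\perp$ be the Weyl embedding \cite{Nirenberg}. Let $\Sigma_s$ be surfaces with spacelike inward mean curvature vectors that converge smoothly to $\Sigma$ as $s\to0$. Let $(X_s,T_0)$ be optimal isometric embeddings of $\Sigma_s$ with $X_s\to X$ in $C^2$. Then
\[\lim_{s\to0}E(\Sigma_s,X_s,T_0,Z)=J[z_w],\qquad w=(X^1,X^2).\]
\end{proposition}
\begin{proof}
Put $w_s=(X_s^1,X_s^2)$. Since $\dv j=0$, we may replace $Z^\top$ in \eqref{cwy} by $*dz_{w_s}$, which converges to $*dz_w$ in $L^2$. Exact forms in $j$ then contribute nothing. Hence we may drop the second term of $j$ and compute the two connection forms in any frames.

On $\Sigma_s$ choose frames converging to $\{e_3,e_4\}$, so that the connection forms tend to $\alpha$. On the images choose frames converging in $C^1$ to the frame formed by the normal of $X$ and $T_0$, so that the connection forms tend to zero. Finally, $\rho$ is bounded and $d\tau\to0$.
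\end{proof}

Chen \cite[Section 4]{Chen} constructs such families $X_s$ near a horizon with $K>0$, provided that $\dv\alpha_H$ stays bounded in $C^{3,\beta}$. We take the limit as the definition on the horizon.

\begin{definition}
For a horizon with $K>0$, the Chen--Wang--Yau angular momentum is the vector $J\in\R^3$ such that $J\cdot n=J[z_w]$, where $w$ is the projection of the Weyl embedding onto the oriented plane $n^\perp$.
\end{definition}

By \eqref{hodge}, $J[z_w]$ is linear in the Killing field and is unchanged by translations of the embedding. So $J$ is well defined up to an isometry of $\R^3$.

\section{Stability and angular momentum}

For a Lipschitz function $u$ on $\Sigma$, put
\[I(u)=\int_\Sigma|\nabla u|^2+(K-\Lambda)u^2 .\]
We write $I_0$ for the same form with $\Lambda=0$. These forms do not involve $\alpha$.

\begin{proposition}\label{basic}
On a stable horizon, $I\geq 0$ and
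\begin{equation}\label{L2}
\int_\Sigma|Y|^2\le I(1)=4\pi-\Lambda A .
\end{equation}
For every Lipschitz function $z$ and every $\lambda\in\R$,
\begin{equation}\label{identity}
I(1)+\lambda^2I(z)-16\pi\lambda J[z]=\int_\Sigma\big|Y-\lambda*(dz+zY)\big|^2+(1+\lambda^2z^2)\mu .
\end{equation}
In particular,
\begin{equation}\label{master}
(8\pi J[z])^2\le(4\pi-\Lambda A)\,I(z).
\end{equation}
\end{proposition}
\begin{proof}
Substitute $K-\Lambda=\mu-\dv Y+|Y|^2$ and integrate by parts. This gives
\[I(u)=\int_\Sigma|du+uY|^2+\mu u^2\ge0 .\]
The case $u=1$ and the Gauss--Bonnet theorem give \eqref{L2}. Because $\langle Y,*Y\rangle=0$, we can write
\[8\pi J[z]=\int_\Sigma\langle Y,*(dz+zY)\rangle .\]
Expanding the square in \eqref{identity} now proves that identity. Its right side is nonnegative for all $\lambda$, and \eqref{master} is the resulting condition on the discriminant.
\end{proof}

\begin{remark}
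Inequalities \eqref{L2} and \eqref{master} also hold for a stable minimal sphere in a maximal slice, which is the setting of \cite{DR}, with $Y=-\alpha$. There the second variation formula and the Hamiltonian constraint give $I(f)\ge\int f^2|\alpha|^2$. Taking $f^2=1+\lambda^2z^2$ yields
\[I(1)+\lambda^2I(z)\ge\int_\Sigma f^2|\alpha|^2+\lambda^2f^{-2}|\nabla z|^2\ge16\pi\lambda J[z].\]
The inequalities in Theorems A, B and C therefore hold in that setting too.
\end{remark}

\section{The area bound for the Chen--Wang--Yau angular momentum}

By \eqref{L2} it suffices to bound the divergence-free part of $Z^\top$ in $L^2$. No pointwise bound is available, since a long thin surface of small area reaches far from the axis of rotation. The following lemma holds for any metric on $\Sigma$.

\begin{lemma}\label{planar}
Let $w:\Sigma\to\R^2$ be smooth and $1$-Lipschitz, and let $M=\int_\Sigma|dw^1\wedge dw^2|$. Then $M<A$ and
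\[\int_\Sigma|\nabla z_w|^2\le\frac{M(2A-M)}{4\pi}<\frac{A^2}{4\pi}.\]
\end{lemma}
\begin{proof}
Write $z=z_w$ and $dw^1\wedge dw^2=\omega\,d\Sigma$. The function $\omega$ is continuous, satisfies $|\omega|\le1$, and has integral zero. It therefore vanishes somewhere, and $M<A$.

We may assume that $z$ is not constant. For a regular value $t\in(\min z,\max z)$, let $U_t=\{z<t\}$. Let $a(t)$ be its area and $L(t)$ the length of its boundary, and put
\[F(t)=\int_{z=t}|\nabla z|\,ds>0,\qquad\text{noting that}\qquad a'(t)=\int_{z=t}\frac{ds}{|\nabla z|}.\]
By \eqref{hodge} and the divergence theorem,
\begin{equation}\label{flux}
F(t)=2\int_{U_t}\omega=-2\int_{\Sigma\setminus U_t}\omega=\int_{\partial U_t}w^1dw^2-w^2dw^1 .
\end{equation}
The first two expressions, and their average, show that
\begin{equation}\label{cap}
F(t)\le m(a(t)),\qquad m(a):=\min\{2a,\ 2(A-a),\ M\}.
\end{equation}

Any closed plane curve of length $l$, simple or not, satisfies $|\oint x\,dy-y\,dx|\le l^2/2\pi$. Apply this to the image under $w$ of each component of $\partial U_t$. Since $w$ does not increase lengths, the last expression in \eqref{flux} and the Cauchy--Schwarz inequality give
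\[2\pi F(t)\le L(t)^2\le F(t)\,a'(t).\]
Hence $a'(t)\ge2\pi$. Now use the coarea formula, Sard's theorem, \eqref{cap}, and the monotonicity of $a$:
\[\begin{split}
\int_\Sigma|\nabla z|^2=\int F(t)\,dt&\le\frac1{2\pi}\int m(a(t))\,a'(t)\,dt\\
&\le\frac1{2\pi}\int_0^Am(a)\,da=\frac{A^2-(A-M)^2}{4\pi}.\qedhere
\end{split}\]
\end{proof}

\begin{theorem}\label{thmA}
Let $\Sigma$ be a stable horizon, and let $w$ and $M$ be as in Lemma \ref{planar}. Then
\begin{equation}\label{A}
(8\pi J[z_w])^2\le M(2A-M)\Big(1-\frac{\Lambda A}{4\pi}\Big).
\end{equation}
If $\Lambda\ge0$, it follows that $8\pi|J[z_w]|<A$. In particular Theorem A holds.
\end{theorem}
\begin{proof}
By \eqref{J}, $(8\pi J[z_w])^2\le\int|Y|^2\int|\nabla z_w|^2$. Apply \eqref{L2} and Lemma \ref{planar}. The projection of an isometric embedding onto a plane is $1$-Lipschitz. For a convex surface it covers its image twice, so $M=2A_n$. Choosing $n$ parallel to $J$ gives $8\pi|J|<A$.
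\end{proof}

The inequality is strict, so by Proposition \ref{limit} it also holds for the quantities \eqref{cwy} on $\Sigma_s$ when $s$ is small. Convexity was not used in \eqref{A}. The bound applies to every isometric immersion of a stable horizon into a Euclidean space of any dimension.

\section{Angular momentum about an axis}

Let $B=B(p,R)$ be an open geodesic ball in $\Sigma$, and write $|\cdot|$ for area. Define a Lipschitz function by
\[z_B(x)=\frac{|B|-|B(p,d(p,x))|}{2\pi}\quad\text{for }x\in B,\qquad z_B=0\quad\text{outside }B.\]
The field $*dz_B$ is tangent to the geodesic circles about $p$. On a circle of length $L$ it has speed $L/2\pi$. Inside the injectivity radius it therefore generates an area-preserving rotation of period $2\pi$.

\begin{definition}
An axis of $\Sigma$ is a pair of disjoint geodesic balls $B_i=B(p_i,r_i)$, $i=1,2$, with $r_i>0$ and areas $a_i\le A/2$. The angular momentum about the axis is $J[z]$, where $z=z_{B_1}-z_{B_2}$.
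\end{definition}

Any two distinct points are the centers of an axis. If $B_i(a)$ denotes the ball of area $a$ about $p_i$, then
\[J[z]=\frac1{16\pi^2}\left(\int_0^{a_1}\!\!\int_{B_1(a)}d\alpha\,da-\int_0^{a_2}\!\!\int_{B_2(a)}d\alpha\,da\right).\]
This quantity varies continuously under $C^0$ changes of $\sigma$ and $d\alpha$. If $\sigma$ is axially symmetric and the $B_i$ are the polar caps of area $A/2$, then $*dz$ is the Killing field.

\subsection{The inequality}

\begin{theorem}\label{thmB}
On a stable horizon, the angular momentum about any axis satisfies
\begin{equation}\label{B}
(8\pi J[z])^2\le A^2\Big(1-\frac{\Lambda A}{4\pi}\Big)\Big(1-\frac{\Lambda A}{12\pi}\Big).
\end{equation}
\end{theorem}
\begin{proof}
The balls are disjoint, so $d(p_1,p_2)\ge r_1+r_2$, and neither closed ball is all of $\Sigma$. Lemma \ref{ball} in the appendix gives
\[I(z)=I(z_{B_1})+I(z_{B_2})\le b(a_1)+b(a_2),\qquad b(a)=\frac{a^2}{2\pi}-\frac{\Lambda a^3}{12\pi^2}.\]
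By \eqref{L2} we have $\Lambda A\le4\pi$. Hence $b'(a)=\frac a\pi\big(1-\frac{\Lambda a}{4\pi}\big)$ is positive on $(0,A/2]$, and
\begin{equation}\label{Iz}
I(z)\le2b(A/2)=\frac{A^2}{4\pi}\Big(1-\frac{\Lambda A}{12\pi}\Big).
\end{equation}
Insert this in \eqref{master}.
\end{proof}

\subsection{The case of equality}

Rescale so that $A=4\pi$, and suppose $\Lambda<1$. Let $\lambda^2=(1-\Lambda)/(1-\Lambda/3)$, and consider the following data on the sphere, with $-1\le z\le1$:
\begin{equation}\label{model}
\begin{split}
&\sigma=\frac{dz^2}{\eta}+\eta\,d\varphi^2,\qquad
\eta=\frac{(1-z^2)\big(2-\Lambda+\frac13\Lambda\lambda^2z^2\big)}{1+\lambda^2z^2},\\
&Y=\frac{\lambda*dz-\lambda^2z\,dz}{1+\lambda^2z^2}.
\end{split}
\end{equation}
This metric is that of the extreme Kerr--(anti-)de Sitter horizon with Boyer--Lindquist parameters $r^2=1/(2-\Lambda)$ and $a^2=\lambda^2r^2$, where $z$ is the cosine of the polar angle; see \cite[Section 3]{GRS}. That horizon is marginally stable and attains equality in \eqref{B}. By the next theorem, its one-form $Y$ is therefore the one in \eqref{model}.

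\begin{theorem}\label{rigid}
Suppose equality holds in \eqref{B} and $J[z]\ne0$. Then $a_1=a_2=A/2$ and $T(\ell,\lb)=0$. After rescaling to $A=4\pi$, the data $(\sigma,Y)$ are given by \eqref{model} for one of the two signs of $\lambda$.
\end{theorem}
\begin{proof}
Since $J[z]\neq0$, we have $\Lambda<1$, and equality holds in both \eqref{master} and \eqref{Iz}. Thus $a_1=a_2=2\pi$ and $B_1\cup B_2$ is dense. Put $\lambda=8\pi J[z]/I(z)$. Then $\lambda^2=I(1)/I(z)=(1-\Lambda)/(1-\Lambda/3)$, and the left side of \eqref{identity} vanishes. It follows that $\mu=0$, hence $T(\ell,\lb)=0$, and that $u=\lambda z$ satisfies
\[du=-uY-*Y\qquad\text{almost everywhere.}\]
As $Y$ is smooth and $u$ is Lipschitz, $u$ is smooth on $\Sigma$. Solving for $Y$ gives $Y=(*du-u\,du)/(1+u^2)$, as in \eqref{model}. Substituting this in $\mu=0$ gives
\begin{equation}\label{Keq}
K=\Lambda+\frac{u\Delta u}{1+u^2}+\frac{2|\nabla u|^2}{(1+u^2)^2}.
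\end{equation}

We next show that $B_1$ contains no cut point of $p_1$. On $B_1$ write $z=\zeta(r)$, where $r=d(p_1,\cdot)$. Restricting $z$ to a minimizing geodesic from $p_1$ to $p_2$ shows that $\zeta$ is smooth on $[0,r_1]$. For almost every $r$, the number $-2\pi\zeta'(r)$ is the length of the circle of radius $r$. The cut distance is continuous, so the geodesics from $p_1$ close to the chosen one also minimize up to length $r_1$. These lengths are therefore bounded below on compact subsets of $(0,r_1)$, and $\zeta'<0$ there. Consequently $r=\zeta^{-1}\circ z$ is smooth on $B_1\setminus\{p_1\}$. The integral curves of $\nabla r$ prolong every minimizing geodesic that ends in $B_1\setminus\{p_1\}$, which proves the claim.

We may now write $\sigma=dr^2+h(r,\varphi)^2d\varphi^2$ on $B_1$. We have $K=-h_{rr}/h$ and $\Delta u=u''+u'h_r/h$, so \eqref{Keq} becomes
\[h_{rr}+\frac{uu'}{1+u^2}\,h_r+\Big(\Lambda+\frac{uu''}{1+u^2}+\frac{2u'^2}{(1+u^2)^2}\Big)h=0 .\]
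The coefficients are smooth functions of $r$ alone, and $h=0$, $h_r=1$ at $r=0$. Hence $h$ does not depend on $\varphi$, and $\zeta'=-h$.

Regard $\eta=h^2$ as a function of $z\in(0,1]$, and let primes now denote $z$-derivatives. Then $|\nabla z|^2=\eta$, $\Delta z=\eta'$ and $K=-\eta''/2$. Equation \eqref{Keq} reads
\[\eta''+\frac{2\lambda^2z\,\eta'}{1+\lambda^2z^2}+\frac{4\lambda^2\eta}{(1+\lambda^2z^2)^2}=-2\Lambda,\qquad\eta(1)=0,\quad\eta'(1)=-2 .\]
In terms of $P=(1+\lambda^2z^2)\eta$, the equation is
\[(1+\lambda^2z^2)P''-2\lambda^2zP'+2\lambda^2P=-2\Lambda(1+\lambda^2z^2)^2 .\]
Using $\lambda^2(1-\Lambda/3)=1-\Lambda$, one checks that $P=(1-z^2)(2-\Lambda+\frac13\Lambda\lambda^2z^2)$ solves this initial value problem. So $\eta$ is the function in \eqref{model}.

The same argument applies to $-z$ on $B_2$. Since $\eta$ is even and $B_1\cup B_2$ is dense, the equations $|\nabla z|^2=\eta(z)$ and $\Delta z=\eta'(z)$ hold on all of $\Sigma$. Together they give $\nabla^2z=\frac12\eta'\sigma$. Thus $*dz$ is a Killing field, and $\sigma$ has the form \eqref{model}.
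\end{proof}

\section{General rotations and the spin of a horizon}

Call $\xi$ a \emph{rotation field} if it generates a smooth effective circle action of period $2\pi$ that preserves area. Such an action has two fixed points and is free elsewhere. The period of the orbit $\{z=t\}$ of $\xi=*dz$ is $\int_{z=t}ds/|\nabla z|$, which is the derivative of the area of $\{z<t\}$. We may therefore normalize $z$ to be uniformly distributed on $[-z_0,z_0]$, where $z_0=A/4\pi$.

\subsection{The inequality for an arbitrary rotation field}

\begin{lemma}\label{Ilemma}
For a rotation field, with $e=\nabla z/|\nabla z|$,
\[I(z)=\frac{A^2}{4\pi}\Big(1-\frac{\Lambda A}{12\pi}\Big)-\int_\Sigma z\,(\Lie_\xi\sigma)(e,*e).\]
If $\xi$ is Killing, then also $\int_\Sigma Kz=0$.
\end{lemma}
\begin{proof}
Put $\beta=(\Lie_\xi\sigma)(e,*e)=\nabla^2z(e,e)-\nabla^2z(*e,*e)$ and
\[F(t)=\int_{z<t}\Delta z=\int_{z=t}|\nabla z|\,ds,\qquad\kappa(t)=\int_{z<t}K .\]
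The geodesic curvature of the boundary of the disc $\{z<t\}$ is $(\Delta z-\beta)/(2|\nabla z|)$. The Gauss--Bonnet theorem gives
\begin{equation}\label{GB}
\kappa(t)=2\pi-\frac12F'(t)+\frac12\int_{z=t}\frac{\beta}{|\nabla z|}\,ds .
\end{equation}
Since $\kappa(-z_0)=0$, $\kappa(z_0)=4\pi$ and $F(\pm z_0)=0$, we obtain
\[\int_\Sigma Kz^2=4\pi z_0^2-\int_{-z_0}^{z_0}2t\kappa\,dt=\frac{A^2}{4\pi}-\int_{-z_0}^{z_0}F\,dt-\int_\Sigma z\beta .\]
Now $\int F\,dt=\int_\Sigma|\nabla z|^2$ and $\int_\Sigma z^2=A^3/48\pi^2$, which proves the formula. If $\beta=0$, then \eqref{GB} gives $\int_\Sigma Kz=4\pi z_0-\int\kappa\,dt=0$.
\end{proof}

We have $|z|\le A/4\pi$ and $2\beta^2\le|\Lie_\xi\sigma|^2$. Inequality \eqref{master} then gives the following bound, whose right side depends only on $\sigma$, $\xi$ and $\Lambda$.

\begin{theorem}\label{defect}
For every rotation field $\xi=*dz$ on a stable horizon,
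\[(8\pi J[z])^2\le A^2\Big(1-\frac{\Lambda A}{4\pi}\Big)\Big(1-\frac{\Lambda A}{12\pi}+\frac1{\sqrt2\,A}\int_\Sigma|\Lie_\xi\sigma|\Big).\]
\end{theorem}

The last term cannot be omitted.

\begin{proposition}\label{fails}
The extreme Kerr horizon has rotation fields $*dy$, arbitrarily $C^\infty$-close to the Killing field, with $8\pi J[y]>A$.
\end{proposition}
\begin{proof}
Take $\Lambda=0$ and $\lambda=1$ in \eqref{model}. For any function $y$,
\[8\pi J[y]=\int_\Sigma y\,c(z),\qquad c=-\Big(\frac{\eta}{1+z^2}\Big)'=\frac{4z(3-z^2)}{(1+z^2)^3}.\]
The derivative $c'=12(1-6z^2+z^4)/(1+z^2)^4$ is negative on $[\frac12,1]$. So a primitive $C$ of $c$ is strictly concave there.

Let $y=z\circ\Phi$, where $\Phi$ is any area-preserving diffeomorphism that is supported in $\{z>\frac12\}$ and does not preserve $z$. Then $*dy$ is a rotation field, and $y$ has the same distribution as $z$. Hence
\[0=\int_\Sigma\big(C(y)-C(z)\big)<\int_\Sigma c(z)(y-z)=8\pi J[y]-A .\qedhere\]
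\end{proof}

\subsection{The spin}

An approximate Killing field without closed orbits has no period, and so needs another normalization. Lemma \ref{Ilemma} suggests one. Let $\Lambda\ge0$. For a smooth field $\xi=*dz$, fix the constant in $z$ by $\int_\Sigma Kz=0$, and put
\begin{equation}\label{norm}
\|\xi\|^2=\frac{4\pi}{A^2}I_0(z)+\frac1A\int_\Sigma|\Lie_\xi\sigma|^2 .
\end{equation}
By Lemma \ref{Ilemma}, every Killing field of period $2\pi$ has $\|\xi\|=1$, whatever the metric. On a stable horizon $I_0\ge I\ge0$, so \eqref{norm} is a positive definite quadratic form.

There is a conformal diffeomorphism $x:\Sigma\to S^2\subset\R^3$ with $\int_\Sigma x\,d\Sigma=0$, and it is unique up to $O(3)$. This is the conformal barycenter of \cite{DE}, which was applied to horizons in \cite{AKKL}. Use $x$ to transfer the Killing fields of $S^2$ to $\Sigma$, and let $V$ be the space of their divergence-free parts with respect to $\sigma$. Conformal Killing fields were first used in this way by Korzy\'nski \cite{Korz}, with a different normalization.

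\begin{definition}\label{spin}
The spin of a stable horizon is
\[S=\max\{J[z]:\ *dz\in V,\ \|{*dz}\|\le1\}.\]
\end{definition}

\begin{theorem}\label{thmC}
Let $\Lambda\ge0$. Then $8\pi S\le A$, and equality holds only if $\Lambda=0$ and $(\sigma,d\alpha)$ are the data of an extreme Kerr horizon. If $\sigma$ and $d\alpha$ are invariant under a circle action, then $S$ is the absolute value of the Komar angular momentum.
\end{theorem}
\begin{proof}
By \eqref{master},
\[(8\pi J[z])^2\le(4\pi-\Lambda A)I_0(z)\le A^2\|{*dz}\|^2 .\]
If equality holds throughout for a field of norm one, then $\Lambda=0$ and the field is Killing. Its period is $2\pi$ because its norm is one. So $J[z]$ is the angular momentum about an axis, and Theorem \ref{rigid} applies.

Suppose that the data are invariant under a circle action with generator $\xi_0$. By the uniqueness of $x$, the circle acts on $S^2$ by rotations. Hence $V=\R\xi_0\oplus V'$, where $V'$ is invariant and contains no nonzero fixed vector. The functional $J$ and the norm are both invariant. It follows that $J$ vanishes on $V'$ and that $V'$ is orthogonal to $\xi_0$. Since $\|\xi_0\|=1$, the maximum is attained at $\xi_0$ or $-\xi_0$.
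\end{proof}

The second term of \eqref{norm} can be given any positive weight. It is not needed for the inequality. The inequality also holds for any other choice of $V$, such as a space of approximate Killing fields in the sense of \cite{CW,Lovelace}, once these are normalized by \eqref{norm}.

\section{Electromagnetic charges}

Suppose that $T$ is the sum of a Maxwell stress tensor and a tensor satisfying the dominant energy condition. Let $\mathcal E$ and $\mathcal B$ be the normal components of the electric and magnetic fields, and put $\Phi=\mathcal E+i\mathcal B$. Then \eqref{mu} gives $\mu\ge|\Phi|^2$. Let $q=\frac1{4\pi}\int_\Sigma\Phi$, so that $Q=|q|$ is the total charge.

Fix an axis, and let $\Omega=[0,a_1]\cup[A-a_2,A]$. Define $\Psi:[0,A]\to\mathbb C$ by
\[\Psi(s)=\begin{cases}-2\pi q+\int_{B_1(s)}\Phi,& s\le a_1,\\[2pt] \phantom{-}2\pi q-\int_{B_2(A-s)}\Phi,& s\ge A-a_2,\end{cases}\]
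and by linear interpolation in between. The electromagnetic angular momentum about the axis is
\[J_{em}=\frac1{16\pi^2}\int_\Omega\im(\overline\Psi\Psi')\,ds .\]
In axial symmetry and without magnetic charge, this is, up to sign, the usual term $\frac1{4\pi}\int_\Sigma\mathcal E\,\mathcal A(\xi)$, where $\mathcal A$ is an invariant vector potential.

\begin{theorem}\label{charged}
For any axis of a stable horizon,
\[(8\pi)^2\big(|J[z]|+|J_{em}|\big)^2\le A^2\Big(1-\frac{\Lambda A}{4\pi}-\frac{4\pi Q^2}A\Big)\Big(1-\frac{\Lambda A}{12\pi}+\frac{4\pi Q^2}A\Big).\]
In particular, if $\Lambda=0$, then $A^2\ge(8\pi)^2(|J[z]|+|J_{em}|)^2+(4\pi Q^2)^2$.
\end{theorem}
\begin{proof}
Regard $z$ as a function of the area parameter $s$. It decreases from $a_1/2\pi$ to $-a_2/2\pi$, with $z'=-1/2\pi$ on $\Omega$ and $z=0$ elsewhere. The derivative $\Psi'$ is the average of $\Phi$ over the corresponding level set of $z$. With $W=1+i\nu z$ and $\nu=\pm\lambda$, Jensen's inequality gives
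\[\int_\Sigma(1+\lambda^2z^2)\mu\ge\int_0^A|W|^2|\Psi'|^2\,ds .\]
Almost everywhere on $[0,A]$ we have
\[|W|^2|\Psi'|^2=|(W\Psi)'|^2-\nu^2z'\,(z|\Psi|^2)'-2\nu z'\im(\overline\Psi\Psi').\]
Since $\Psi(A)=-\Psi(0)=2\pi q$ and $|W(A)+W(0)|\ge2$, the first term on the right has integral at least $16\pi^2Q^2/A$. The second has integral $-\lambda^2Q^2(a_1+a_2)\ge-\lambda^2Q^2A$. The third has integral $16\pi\nu J_{em}$. Together with \eqref{identity} and \eqref{Iz}, this gives
\[\Big(4\pi-\Lambda A-\frac{16\pi^2Q^2}A\Big)+\lambda^2\Big(\frac{A^2}{4\pi}-\frac{\Lambda A^3}{48\pi^2}+Q^2A\Big)\ge16\pi\lambda\,(J[z]\pm J_{em})\]
for all $\lambda$ and both signs. The theorem is the condition on the discriminant.
\end{proof}

The right side is the one found in axial symmetry in \cite{GJR,BK}, where it is attained by the extreme Kerr--Newman(--de Sitter) horizons.

\section{Conclusion}

For a stable horizon with no symmetry and $\Lambda\ge0$, we have shown the following.

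1. If the Gauss curvature is positive, the Chen--Wang--Yau angular momentum satisfies $8\pi|J|<A$.

2. With no condition on the curvature, the angular momentum about every axis satisfies $8\pi|J|\le A$, and so does the spin $S$. In both cases equality singles out the extreme Kerr horizon.

3. The sharp refinements by charge and cosmological constant hold for the angular momentum about every axis.

4. For a general area-preserving rotation the inequality can fail, by an amount controlled by $\Lie_\xi\sigma$.

5. Whenever the Penrose inequality $A\le16\pi m^2$ holds for $\Sigma$ (see \cite{OA2} for the recent work on this inequality), each of the quantities in items 1 and 2 is at most $2m^2$.

The three definitions reduce to the Komar integral in axial symmetry, but we do not claim that they agree in general. The constant in item 1 is not attained, and we do not know its best value among horizons of positive curvature.

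\appendix
\section{Geodesic balls}

We use the following result of Fiala \cite{Fiala}, Hartman \cite{Hartman}, and Shiohama and Tanaka \cite{ST}, in the form recalled in \cite{Castillon}. On a complete noncompact surface, let $L(r)$ be the length of the geodesic circle of radius $r$ about a point $p$, and let $\kappa(r)=\int_{B(p,r)}K$. Then $L'\le2\pi\chi(B(p,r))-\kappa(r)$ for almost every $r$, where $\chi$ now denotes the Euler characteristic. Moreover $L(r_2)-L(r_1)\le\int_{r_1}^{r_2}L'\,dr$ for $r_1<r_2$. Since $\chi(B(p,r))\le1$, it follows that
\begin{equation}\label{fiala}
L'\le2\pi-\kappa\qquad\text{in the sense of distributions.}
\end{equation}

\begin{lemma}\label{ball}
Let $B=B(p,R)\subset\Sigma$ have area $a$, and suppose that some point of $\Sigma$ has distance greater than $R$ from $p$. Then
\[\int_\Sigma|\nabla z_B|^2+Kz_B^2\le\frac{a^2}{2\pi},\qquad\int_\Sigma z_B^2=\frac{a^3}{12\pi^2}.\]
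\end{lemma}
\begin{proof}
Remove such a point, and enlarge the metric in a small neighborhood of it so that the metric becomes complete. This does not change the balls of radius at most $R$ about $p$, so \eqref{fiala} holds on $(0,R)$.

The function $L$ is nonnegative and bounded, and it is smooth near $r=0$ with $L(0)=0$. Mollify \eqref{fiala}, multiply by the mollified $L$, and pass to the limit. This gives $(L^2)'\le2L(2\pi-\kappa)$ in the sense of distributions.

Write $z_B=\zeta(r)$. Then $\zeta\ge0$, $\zeta(0)=a/2\pi$ and $\zeta(R)=0$, and the coarea formula gives $\zeta'=-L/2\pi$. Testing the last inequality against $\zeta/2\pi$, we obtain
\[\int_\Sigma|\nabla z_B|^2=\frac1{4\pi^2}\int_0^RL^3\,dr\le\frac1\pi\int_0^R\zeta L\,(2\pi-\kappa)\,dr=-\int_0^R(\zeta^2)'(2\pi-\kappa)\,dr .\]
The right side equals $2\pi\zeta(0)^2-\int_\Sigma Kz_B^2$, which proves the first assertion. The second holds because $2\pi z_B$ is uniformly distributed on $[0,a]$ with respect to area on $B$.
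\end{proof}

\end{document}
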